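\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{On the equichordal problem for powers of chords and for sections of convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
An interior point of a planar convex body is called {\it $k$-equichordal} if it divides every chord through it into two segments whose lengths have a constant sum of $k$-th powers. The classical Equichordal Problem asked whether a body can have two such points for $k=1$. It was answered negatively by M.~Rychlik in 1997. The question for other exponents goes back to R.~Gardner. For integer $k\geq2$ it governs the volumes of $k$-dimensional sections of convex bodies. We prove that two $k$-equichordal points never exist if $1<k\leq3$. As an application, we show that a convex body in $\rr^3$ has at most one interior point through which all the plane sections have equal areas, and we prove the same for hyperplane sections in $\rr^4$. No regularity of the boundary and no bound on the distance between the points are assumed. The argument also gives a short proof of Rychlik's theorem. Exponents $k>3$ are not covered.
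\end{abstract}
\tableofcontents

\section{Bodies with two $k$-equichordal points. Introduction and main results}

Let $K\subset\rr^2=\cc$ be a compact set. We say that $K$ is {\it star-shaped at $p$} if
$$K=\{p+se^{i\theta}\ :\ \theta\in\rr,\ 0\leq s\leq\rho_p(\theta)\},$$
where the {\it radial function} $\rho_p$ is positive, continuous and $2\pi$-periodic. A convex body is star-shaped at each of its interior points.

\begin{definition} Let $k\neq0$. A point $p$ is {\it $k$-equichordal} for $K$ if $K$ is star-shaped at $p$ and the sum $\rho_p(\theta)^k+\rho_p(\theta+\pi)^k$ does not depend on $\theta$.
\end{definition}

\begin{example} Bodies with one $k$-equichordal point abound: take $\rho_p^k=1+f$, where $f$ is small and $f(\theta+\pi)=-f(\theta)$. Both foci of an ellipse are $(-1)$-equichordal.
\end{example}

M.~Fujiwara \cite{fuj} and W.~Blaschke, H.~Rothe and R.~Weitzenb\"ock \cite{brw} asked whether a convex body can have two $1$-equichordal points. See \cite{klee} and \cite[Problem A1]{cfg} for the history. E.~Wirsing \cite{wir} proved that the boundary of such a body would be analytic. R.~Sch\"afke and H.~Volkmer \cite{sv} excluded pairs of points that are close to each other. They showed that the obstruction to closing up the boundary is then non-zero but exponentially small, so that no finite order of perturbation theory detects it. The complete negative solution is due to M.~Rychlik \cite{ry}, who studied the Riemann surface of a hypothetical invariant curve of a multivalued algebraic map.

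The exponent $k=-1$ was considered by V.~Klee \cite{klee} and K.~Falconer \cite{fal}. Arbitrary exponents were introduced by R.~Gardner \cite{gar1}. For the problem of two $k$-equichordal points and its relation to sections see \cite[Chapters 6 and 7]{gar2}. To the best of our knowledge, the problem has remained open for every $k>1$.

In this paper we solve it for $1<k\leq3$. This range contains the exponents that correspond to hyperplane sections in dimensions three and four. The planar results are stated in Subsection 1.1, and their application to sections is given in Subsection 1.2.

\subsection{Main results. Uniqueness of a $k$-equichordal point}

\begin{theorem}\label{tmain} Let $1\leq k\leq3$. Then a compact planar set has at most one $k$-equichordal point.
\end{theorem}

The case $k=1$ is Rychlik's theorem. We do not use it, and we include it because it costs only a few additional lines.

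We deduce Theorem \ref{tmain} from a statement about a functional equation. Place the two points at $0$ and $a\in(0,1)$, and let the constant sum be $1$. Define positive numbers $r_*$, $R_*$ and $\lambda<1$ by
\begin{equation}\label{axis}
R_*-r_*=a,\qquad r_*^k+R_*^k=1,\qquad \lambda=r_*/R_*.
\end{equation}
A holomorphic function $f$ will be called {\it symmetric} if $f(-\theta)=f(\theta)$ and $f(\bar\theta)=\overline{f(\theta)}$. All powers and logarithms below are the principal ones. We look for symmetric germs $R$, $r$ at $0$ with $R(0)=R_*$, $r(0)=r_*$, such that
\begin{equation}\label{feq}
R^k+r^k=1,\qquad R(\theta)e^{\pm i\theta}-a=r(\varphi(\theta))\,e^{\pm i\varphi(\theta)}
\end{equation}
for some holomorphic germ $\varphi$ with $\varphi(0)=0$. The second equation says that $R$ and $r$ are the radial functions of one curve with respect to the poles $0$ and $a$.

\begin{proposition}\label{pgerm} Let $k\geq1$. For every $a\in(0,1)$ system \eqref{feq} has a unique solution $R=R_a$, $r=r_a$. If $a_j\to a$, then $R_{a_j}\to R_a$ uniformly on a complex neighborhood of $0$.
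\end{proposition}

\begin{proof} Given $(\theta,R)$ close to $(0,R_*)$, define $(\varphi,\ell)$ close to $(0,r_*)$ by $Re^{\pm i\theta}-a=\ell e^{\pm i\varphi}$. The map
$$(\theta^2,R)\mapsto(\varphi^2,(1-\ell^k)^{1/k})$$
is holomorphic, real, and analytic in $a$. It fixes $(0,R_*)$ and preserves the line $\theta^2=0$. Its multiplier along this line is $-\lambda^{k-1}\in[-1,0)$, and the other multiplier is $\lambda^{-2}>1$. System \eqref{feq} means that the graph of $R$, as a function of $\theta^2$, is invariant. The strong unstable curve is such a graph. By Poincar\'e's theorem it is holomorphic and depends holomorphically on the parameter, see, e.g., \cite{cfl}. It is the only holomorphic invariant graph through $(0,R_*)$, since the invariance equation determines the $j$-th Taylor coefficient from the previous ones after division by $\lambda^{-2j}+\lambda^{k-1}\neq0$.
\end{proof}

Set $\Pi=\{\theta\in\cc:\ |\re\theta|<\pi/2\}$.

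\begin{theorem}\label{tan} Let $1\leq k\leq3$ and $0<a<1$. Then the germs $R_a$, $r_a$ extend to functions $R$, $r$ that are holomorphic on $\Pi$ and continuous on $\overline\Pi$. They have the following properties.

1) One has $R^k+r^k=1$ and $\re r^k<\frac12$ on $\Pi$.

2) If $\theta,\psi\in(0,\frac\pi2)$, $s>0$ and $R(\theta)e^{i\theta}-a=se^{i\psi}$, then $s=r(\psi)$.

3) One has $r(\frac\pi2)^k<\frac12$.
\end{theorem}

The number $\frac12-r(\frac\pi2)^k$ is the obstruction to closing up the boundary. Statement 3) gives its sign for all $a$ at once.

\begin{remark} The reduction of the equichordal problem to an analytic invariant curve, and the idea of continuing this curve to the complex domain, come from \cite{wir,sv,ry}. Complex continuation was used by C.~Amick and J.~McLeod \cite{am} to exclude a connecting orbit of a differential equation for all values of a parameter. Proposition \ref{ppole} and the description of the domain $D$ in Subsection 3.3 are close to the inversion lemmas of free probability due to P.~Biane \cite{bia} and to S.~Belinschi and H.~Bercovici \cite{bb}. We prove the versions that we need. The new ingredient is the inequality $\re r^k<\frac12$, together with the count of zeros that preserves it as $a$ varies.
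\end{remark}

\begin{remark} The restriction $k\leq3$ enters only through the implication
\begin{equation}\label{k3}
\re z\geq0,\quad \re z^k>0\quad\Longrightarrow\quad|\arg z|<\frac{\pi}{2k}.
\end{equation}
We make no claim for $k>3$ or for $k<1$.
\end{remark}

\subsection{Application to sections of convex bodies}

\begin{corollary}\label{csec} Let $k\in\{2,3\}$, $n>k$, and let $K\subset\rr^n$ be a convex body. There is at most one interior point $p$ of $K$ such that all the sections of $K$ by $k$-dimensional affine subspaces through $p$ have the same $k$-dimensional volume.
\end{corollary}

\begin{proof} Let $p$ be such a point, and let $\rho_p:S^{n-1}\to\rr$ be the radial function of $K$ at $p$. For a $k$-dimensional vector subspace $L$ the volume of $K\cap(p+L)$ equals $\frac1k\int_{S^{n-1}\cap L}\rho_p^k$. By Funk's theorem, an even continuous function on a sphere is determined by its integrals over the great subspheres of codimension one, see \cite[Appendix C]{gar2}. Applying this in every $(k+1)$-dimensional subspace shows that $\rho_p(e)^k+\rho_p(-e)^k$ is constant. If there were two such points, both would be $k$-equichordal for any planar section of $K$ containing them. This contradicts Theorem \ref{tmain}.
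\end{proof}

\section{Proof of Theorem \ref{tmain} modulo Theorem \ref{tan}}

Suppose that $K$ has two $k$-equichordal points $q=0$ and $p=a>0$, with constant sums $C_q$ and $C_p$. For $k=1$ both constants equal the length of the chord through $p$ and $q$. For $k>1$, polar coordinates at $p$ give
$$\int_K|\im z|^{k-2}\,d\,\mathrm{area}=\frac{C_p}k\int_0^\pi\sin^{k-2}\theta\,d\theta,$$
and the same holds at $q$. Hence $C_p=C_q$ in all cases. After a homothety we have $C_p=C_q=1$. Then $\rho_p,\rho_q<1$, and so $a<1$.

\begin{claim}\label{claxis} One has $\rho_p(0)=\rho_q(\pi)=r_*$.
\end{claim}

\begin{proof} Set $s_p=\rho_p(0)$ and $s_q=\rho_q(\pi)$. Then
$$s_p^k+(s_q+a)^k=1=(s_p+a)^k+s_q^k,$$
so it suffices to show that $s_p=s_q$. For $k>1$ this holds because $(s+a)^k-s^k$ is strictly increasing.

Let $k=1$, and set $h(s,t)=(s-t)_++(1-s-t)_+$. Integrating $|\im z|^{-1}$ over $K\cap\{|\im z|>\varepsilon\}$ in both systems of polar coordinates yields
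$$\int_0^\pi\Big[h\Big(\rho_p(\theta),\frac\varepsilon{\sin\theta}\Big)-h\Big(\rho_q(\theta),\frac\varepsilon{\sin\theta}\Big)\Big]\frac{d\theta}{\sin\theta}=0.$$
The bracket vanishes unless $t=\varepsilon/\sin\theta$ lies in a fixed compact subset of $(0,1]$. Pass to the variable $t$ near $\theta=0$ and near $\theta=\pi$, use that $h(s,t)=h(1-s,t)$, and let $\varepsilon\to0$. We obtain $\int_0^1[h(s_p,t)-h(s_q,t)]\,dt/t=0$. This means that the function $s\log s+(1-s)\log(1-s)$ takes equal values at $s_p$ and $s_q$. Thus $s_q=s_p$ or $s_q=1-s_p$. The latter is impossible, as $s_p+s_q=1-a$.
\end{proof}

\begin{claim}\label{clgraph} One has $\rho_p=r$ on $(0,\frac\pi2)$.
\end{claim}

\begin{proof} Fix $\theta_0\in(0,\frac\pi2)$, set $s_0=\rho_p(\theta_0)$, and define recursively
$$a+s_ne^{i\theta_n}=S_{n+1}e^{i\theta_{n+1}},\qquad s_{n+1}=(1-S_{n+1}^k)^{1/k},$$
with $S_{n+1}>0$ and $0<\theta_{n+1}<\theta_n$. Set $K_0=K$ and $K_{n+1}=a-K_n$. The points $0$ and $a$ are $k$-equichordal for each $K_n$. If $a+s_ne^{i\theta_n}\in\partial K_n$, then the opposite end of its chord through $0$ is $-s_{n+1}e^{i\theta_{n+1}}$. Hence $a+s_{n+1}e^{i\theta_{n+1}}\in\partial K_{n+1}$, and the recursion is well defined. One has
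$$\cot\theta_{n+1}=\cot\theta_n+\frac a{s_n\sin\theta_n}\geq(1+a)\cot\theta_n.$$
So $\theta_n\to0$ geometrically, and $s_n\to r_*$ by Claim \ref{claxis}. In particular, $e_n:=s_n-r(\theta_n)\to0$.

Near $(0,r_*)$ the map $(\theta_n,s_n)\mapsto(\theta_{n+1},s_{n+1})$ is analytic, and it preserves the graph of $r$ by \eqref{feq}. Therefore $e_{n+1}=M(\theta_n,s_n)e_n$ for large $n$, where $M$ is analytic and $M(0,r_*)=-\lambda^{1-k}$. If $k>1$, then $|M(\theta_n,s_n)|>1$ for large $n$. If $k=1$, then $M(0,s)\equiv-1$, so $|M(\theta_n,s_n)|=1+O(\theta_n)$. In both cases $e_n\to0$ forces $e_n=0$ for large $n$.

Finally, $e_{n+1}=0$ implies $S_{n+1}=R(\theta_{n+1})$, and then $e_n=0$ by Statement 2) of Theorem \ref{tan}. Thus $e_0=0$.
\end{proof}

Apply Claim \ref{clgraph} to $K$ and to its mirror image in the real axis. By continuity, $\rho_p(\frac\pi2)=\rho_p(-\frac\pi2)=r(\frac\pi2)$. Hence $2r(\frac\pi2)^k=1$, which contradicts Statement 3) of Theorem \ref{tan}. Theorem \ref{tmain} is proved.

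\section{Proof of Theorem \ref{tan}}

\subsection{Plan of the proof}

From now on $k\in[1,3]$ is fixed.

\begin{definition} A symmetric holomorphic function $W$ on $\Pi$ is {\it admissible} for $a$ if $W(0)=R_*^k$ and $\re W\geq\frac12$. When $k=1$, we also require that $\re W\leq1$. Let $\mathcal A$ be the set of those $a\in(0,1)$ for which the germ $R_a^k$ extends to an admissible function.
\end{definition}

Step 1. In Subsection 3.2 we take the complex curve with radial function $R=W^{1/k}$ at the pole $0$, where $W$ is admissible. We show that its radial function $r$ at the pole $a$ is holomorphic on all of $\Pi$. It is determined by the values of $R$ on a compact subset of $\Pi$.

Step 2. In Subsection 3.3 we prove the Main Lemma \ref{lmain}: for $a\in\mathcal A$ the inequality $\re r^k\leq\frac12$ cannot turn into an equality on the boundary. To this end we intersect the curve with its mirror image under the reflection that exchanges the poles. The non-strict inequality implies that the intersection number is one. A real intersection point is always present, and an equality would produce a second one.

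Step 3. In Subsection 3.4 we show that $\mathcal A$ is non-empty and closed, and we deduce from Step 2 that it is open.

We write $\theta=u+iv$ and
$$m(\theta)=\frac{\cos u}{\cosh v},\qquad\Pi_\varepsilon=\{\theta\in\Pi:\ m(\theta)>\varepsilon\},\quad 0\leq\varepsilon<1.$$
The function $w=\tan(\theta/2)$ maps $\Pi=\Pi_0$ conformally onto the unit disk, and $m=(1-|w|^2)/(1+|w|^2)$. Thus the sets $\Pi_\varepsilon$ are concentric disks in the coordinate $w$.

\subsection{Change of pole in the complex domain}

Let $R$ be a symmetric holomorphic function without zeros on $\Pi_\varepsilon$, with $R(0)>a$. Set
$$Z_\pm(\theta)=R(\theta)e^{\pm i\theta}-a,\qquad E=\{\theta\in\Pi_\varepsilon:\ Z_+,Z_-\notin(-\infty,0]\}.$$
On $E$ we define holomorphic functions
\begin{equation}\label{phil}
\varphi=\frac{\log Z_+-\log Z_-}{2i},\qquad\ell=\sqrt{Z_+}\sqrt{Z_-},\qquad\text{so that}\quad Z_\pm=\ell e^{\pm i\varphi}.
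\end{equation}
Then
\begin{equation}\label{cot}
\ell\sin\varphi=R\sin\theta,\qquad\cot\varphi=\cot\theta-\frac a{R\sin\theta}.
\end{equation}
Set $N=\{\theta\in E:\ |\re\varphi|<\pi/2\}$.

\begin{proposition}\label{ppole} Assume that the following inequalities hold for $u>0$:

(i) $\im Z_+>0>\im Z_-$ everywhere in $\Pi_\varepsilon$;

(ii) $\re\big(\cot\theta-\frac a{R\sin\theta}\big)<0$ outside a compact subset of $\Pi_\varepsilon$.

\noindent Then $N$ is relatively compact in $\Pi_\varepsilon$, and $\varphi:N\to\Pi$ is biholomorphic. The function $r=\ell\circ\varphi^{-1}$ is symmetric, and $\re r>0$.
\end{proposition}

\begin{proof} By (i), each point with $u>0$ lies in $E$ and satisfies $0<\re\varphi<\pi$ and $|\arg\ell|<\frac\pi2$. It belongs to $N$ exactly when $\re\cot\varphi>0$. The case $u<0$ is symmetric, since $Z_\pm(-\theta)=Z_\mp(\theta)$. For $u=0$ the numbers $Z_\pm$ are real, so at the points of $E$ they are positive and $\re\varphi=0$, $\ell>0$. Thus $\re\ell>0$ on $E$. The set $N$ is open, so (ii) shows that it is relatively compact. Note also that
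\begin{equation}\label{args}
2|\re\varphi|=|\arg Z_+|+|\arg Z_-|\quad\text{on }E.
\end{equation}

We check that $\varphi:N\to\Pi$ is proper. Let $\theta_j\in N$ converge to a point $\theta_*\in\Pi_\varepsilon\setminus N$. If $\theta_*\in E$, then $|\re\varphi(\theta_j)|\to\frac\pi2$. Otherwise the numbers $Z_\pm(\theta_*)$ are real and one of them is non-positive. If one is negative, then again $|\re\varphi(\theta_j)|\to\frac\pi2$, by \eqref{args}. If one is zero, then the other is not, because $Z_+-Z_-=2iR\sin\theta$ and $Z_\pm(0)>0$. In this case $|\im\varphi(\theta_j)|\to\infty$. So the map is proper, and it sends each component of $N$ onto $\Pi$.

By \eqref{cot}, the only zero of $\varphi$ is $\theta=0$, and it is simple. Hence $N$ is connected and the degree is one. The symmetry of $r$ follows from that of $R$.
\end{proof}

\begin{proposition}\label{padm} Let $W$ be admissible for $a$. Then $R=W^{1/k}$ satisfies (i) and (ii) on $\Pi$. For every $a_0>0$ the compact set in (ii) can be chosen independently of $W$ and of $a\geq a_0$.
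\end{proposition}

\begin{proof} Let $u>0$. The harmonic function $\beta=\arg R$ vanishes for $u=0$, and $|\beta|<\frac\pi{2k}$. The maximum principle for bounded harmonic functions on a strip gives $|\beta|\leq u/k$. For $k=1$ the same argument applies to $R-\frac12$ and gives $|\arg(R-\frac12)|\leq u$. Since $\arg(Re^{\pm i\theta})=\beta\pm u$, these bounds imply (i).

Next, one has
\begin{equation}\label{rey}
\re(R\sin\theta)=\tfrac12|R|\big(e^{-v}\sin(u+\beta)+e^{v}\sin(u-\beta)\big)>0.
\end{equation}
The expression in (ii) therefore has the sign of $\xi-a$, where
\begin{equation}\label{xi}
\xi=\frac{\re\cot\theta}{\re\frac1{R\sin\theta}}=\frac{|R|^2\sin u\cos u}{\re(R\sin\theta)}=\frac{|R|\,m}{\cos\beta-\tanh v\cot u\sin\beta}.
\end{equation}
It suffices to show that $\xi\to0$ uniformly as $m\to0$.

Let $k>1$. As $W$ is a function of $w^2$ with positive real part, the Schwarz Lemma gives $|W|\leq W(0)/m\leq1/m$. Also $\sin(u\pm\beta)\geq c\sin u$ with $c=c(k)>0$. So \eqref{rey} and \eqref{xi} yield $\xi\leq c^{-1}m^{1-1/k}$.

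Let $k=1$. Then $R$ takes values in the strip $0\leq\re R\leq1$, and the Schwarz Lemma gives $|R|\leq1+\log\frac1m$. The bound on $\arg(R-\frac12)$ gives $\re(R\sin\theta)\geq\frac12\sin u\cosh v$. Hence $\xi\leq2m(1+\log\frac1m)^2$.
\end{proof}

For admissible $W$ we now set $\mathcal TW=1-r^k$, with $r$ given by Proposition \ref{ppole}. If $a\in\mathcal A$ and $W$ extends $R_a^k$, then $\mathcal TW=W$, by \eqref{feq} and analytic continuation.

\begin{claim}\label{clcont} Let $a\in\mathcal A$. Then $\varphi^{-1}$, $r$, $W$ and $R$ extend continuously to the closed disk $\overline\Pi\cup\{\pm i\infty\}$. The values of $R$ lie in a compact subset of the open right half-plane.
\end{claim}

\begin{proof} The cluster set of $\varphi^{-1}$ at a boundary point of the disk is a connected compact subset of $\Pi$. It lies in a fiber of the non-constant meromorphic function $Z_+/Z_-$, which equals $e^{2i\varphi}$ on $N$. So it is a single point. Therefore $r^2=(Z_+Z_-)\circ\varphi^{-1}$ extends continuously. So does $r$, since its cluster sets are connected and have at most two points. It remains to recall that $W=1-r^k$, $\re W\geq\frac12$ and $R=W^{1/k}$.
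\end{proof}

\subsection{The Main Lemma. Strict inequality on the boundary}

\begin{lemma}\label{lmain} Let $a\in\mathcal A$. Then $\re\ell(\theta)^k<\frac12$ for every $\theta\in E$ with $|\re\varphi(\theta)|\leq\frac\pi2$.
\end{lemma}

Set $U=\ell^k$. On $N$ we have $U=1-W\circ\varphi$, so $\re U\leq\frac12$, and $U(0)=r_*^k<\frac12$. The maximum principle proves the lemma on $N$. By symmetry, it remains to treat the points where $u>0$ and $\re\varphi=\frac\pi2$. This occupies the rest of the subsection.

The coordinate $x=\cot\theta$ identifies the strip $0<u<\frac\pi2$ with the half-plane $H=\{\re x>0\}$. The line $u=\frac\pi2$ corresponds to the open segment $I=(-i,i)$. The line $u=0$ corresponds to the part $|\im x|>1$ of the imaginary axis together with $\infty$. Set
$$d(x)=\frac a{R\sin\theta}=\frac{a\sqrt{1+x^2}}R,\qquad G(x)=d(x)-x.$$
Thus $G=-\cot\varphi$ on $H$, by \eqref{cot}. According to Claim \ref{clcont}, the function $d$ is continuous on $\overline H$, and for some constants $c,C>0$
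\begin{equation}\label{dbd}
c|1+x^2|^{1/2}\leq|d(x)|\leq C|1+x^2|^{1/2}\ \text{ on }\overline H,\qquad\re d\geq c|d|\ \text{ on }I.
\end{equation}
On the rest of the imaginary axis $\re d=0$. The function $d(x)-bx$, where $b=a/R_*<1$, is bounded, and it is real for $x>0$. The Poisson formula gives
\begin{equation}\label{pois}
d(x)=bx+\int_{-1}^1\frac{\mu(\eta)\,d\eta}{x-i\eta},\qquad\mu(\eta)=\mu(-\eta)=\frac{\re d(i\eta)}\pi\geq c'\sqrt{1-\eta^2},
\end{equation}
with $c'>0$. Hence
$$\re G(x)=(g(x)-1)\re x,\qquad\text{where}\quad g(x)=b+\int_{-1}^1\frac{\mu(\eta)\,d\eta}{|x-i\eta|^2}.$$

The function $g$ tends to $+\infty$ at every point of $\overline I$, by Fatou's lemma, and to $b<1$ at infinity. In $H$ its derivative in $\re x$ is negative. The function $g(is)$ strictly decreases for $s>1$, so $g(is_0)=1$ for a unique $s_0>1$. Consequently,
$$\gamma=\{x\in H:\ g(x)=1\}$$
is a smooth arc, a graph over the interval $|\im x|<s_0$, with endpoints $\pm is_0$. It consists exactly of the points where $\re\varphi=\frac\pi2$. The points of $H$ with $g<1$ correspond to points of $N$. The set
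$$D=\{x\in H:\ g(x)>1\}$$
is the Jordan domain bounded by $\gamma$ and $[-is_0,is_0]$, and $G(D)\subset H$.

Set $J_\pm=\{\pm is:\ 1<s\leq s_0\}$. On $J_+$ we have $G(is)=i\tau(s)$ with $\tau$ real. By \eqref{pois},
$$\tau(s)=(b-1)s-\int_{-1}^1\frac{\mu(\eta)\,d\eta}{s-\eta}<0,\qquad\tau'(s)=g(is)-1>0\ \text{ for }s<s_0.$$
Also $\tau(1)=-1$, because $d(i)=0$. Thus $G(J_+)\subset I$, and $d(is)=i(s+\tau(s))$ has argument $\frac\pi2$. By symmetry $G(J_-)\subset I$. Finally, $G(\gamma)\subset I$ and $G(I)\subset H$. Therefore the function
\begin{equation}\label{defF}
F(x)=\log d(x)-\log d(G(x))
\end{equation}
is holomorphic on $D$ and continuous on $\overline D\setminus\{\pm i\}$, and $|\im F|\leq\pi$. Its zeros correspond to the intersections with the mirror image mentioned in Step 2.

We record the boundary behavior of $F$. First,
\begin{equation}\label{onJ}
\im F>0\ \text{ on }J_+,\qquad\im F<0\ \text{ on }J_-,
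\end{equation}
since there $\arg d=\pm\frac\pi2$, while $|\arg d\circ G|<\frac\pi2$. Second,
\begin{equation}\label{corner}
\re F(x)\to-\infty\quad\text{as }x\to\pm i,\ x\in\overline D.
\end{equation}
Indeed, as $x\to i$, both $|d(x)|$ and $|G(x)+i|$ are of exact order $|x-i|^{1/2}$, by \eqref{dbd}. So $|d(G(x))|$ is of order $|x-i|^{1/4}$.

\begin{claim}\label{clgamma} The function $d$ extends holomorphically across $G(\gamma)$, and $F$ extends holomorphically across $\gamma$. One has $\re F\geq0$ on $\gamma$. If $\re U=\frac12$ at a point $x_*\in\gamma$, then $F(x_*)=F'(x_*)=0$.
\end{claim}

\begin{proof} On $\gamma$ the derivative of $\re G$ in $\re x$ is negative, so $G'\neq0$. Hence $\varphi$ is locally invertible at each corresponding point $\theta$. The formula $W\circ\varphi=1-\ell^k$ then extends $W$, and thus $R$, holomorphically to a neighborhood of $\varphi(\theta)$. By symmetry they also extend to a neighborhood of $\overline{\varphi(\theta)}$. Since $\re\varphi=\frac\pi2$, one has $G(x)=\cot\overline\varphi$. This proves the first statement.

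On $\gamma$ the number $\sin\varphi=\sin\overline\varphi$ is positive. By \eqref{cot},
$$d(x)=\frac a{\ell\sin\varphi},\qquad d(G(x))=\frac a{\overline{R(\varphi)}\sin\varphi}.$$
Since $R(\varphi)^k=1-U$, we get
\begin{equation}\label{Fgam}
F=\tfrac1k\log(1-\overline U)-\log\ell,\qquad e^{kF}=\frac{1-\overline U}U=1+\frac{1-2\re U}U\quad\text{on }\gamma.
\end{equation}
By continuity $\re U\leq\frac12$ on $\gamma$. Hence $|1-\overline U|\geq|U|$ and $\re F\geq0$.

Let $\re U=\frac12$ at $x_*$. Then $1-\overline U=U$ there, and \eqref{k3} gives $\log\ell=\frac1k\log U$. So $F(x_*)=0$. The smooth function $1-2\re U$ on $\gamma$ attains its minimum $0$ at $x_*$. By \eqref{Fgam}, the derivative of $F$ along $\gamma$ vanishes at $x_*$.
\end{proof}

For $0<t\leq1$ set
$$F_t(x)=\log\big(t\,d(x)\big)-\log d\big(t\,d(x)-x\big).$$
This is defined for all $x\in I$, and $F_1=F$.

\begin{claim}\label{clseg} If $F_t(x)=0$ for some $x\in I$, then $t=1$ and $x\in G(\gamma)$. Moreover, $|e^{F_t(x)}|\leq C_1(t|d(x)|)^{1/2}$ on $I$, with $C_1$ independent of $t$ and $x$.
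\end{claim}

\begin{proof} Set $x_1=t\,d(x)-x\in H$. If $F_t(x)=0$, then $d(x_1)=t\,d(x)=x+x_1$. So $G(x_1)=x$ is imaginary, that is, $x_1\in\gamma$. Furthermore, $F(x_1)=\log t$. Claim \ref{clgamma} gives $t=1$.

By \eqref{dbd}, one has $|1+x_1^2|\geq\re x_1\geq ct|d(x)|$. Hence $|d(x_1)|\geq c\,(ct|d(x)|)^{1/2}$, which is the required estimate.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lmain}] Suppose that $\re U=\frac12$ at some $x_*\in\gamma$.

By \eqref{corner}, $F\not\equiv0$. By \eqref{onJ} and Claims \ref{clgamma} and \ref{clseg}, the boundary zeros of $F$ lie in $\gamma\cup G(\gamma)$, and $F$ extends holomorphically near each of them. So $F$ has finitely many zeros in $\overline D$. Surround the boundary zeros by small disjoint disks that contain no other zeros. Choose a continuous function $0\leq\chi\leq1$ with compact support in these disks and equal to $1$ near their centers. For small $\delta>0$ define
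$$\widetilde F(x)=\begin{cases}F(x)+\delta\chi(x)&\text{in the disks centered on }\gamma,\\ F_{1-\delta\chi(x)}(x)&\text{in the disks centered on }I,\\ F(x)&\text{elsewhere.}\end{cases}$$
As $\delta\to0$, the difference $\widetilde F-F$ tends to zero uniformly. So for small $\delta$ every zero of $\widetilde F$ in $\overline D$ has a neighborhood on which $\widetilde F$ is holomorphic and non-constant. By \eqref{onJ} and Claims \ref{clgamma} and \ref{clseg}, there are no zeros on $\partial D$. By \eqref{corner}, the map $\widetilde F/(1+|\widetilde F|)$ extends continuously to $\overline D$, with value $-1$ at $\pm i$. Hence the number of zeros of $\widetilde F$ in $D$, counted with multiplicities, equals its winding number along $\partial D$.

We compute this number, starting from $-i$ with $\arg\widetilde F=-\pi$. The argument stays in $(-\pi,0)$ along $J_-$, in $[-\frac\pi2,\frac\pi2]$ along $\gamma$, and in $(0,\pi)$ along $J_+$. So it arrives at $i$ with the value $\pi$. On $I$ consider the homotopy $F_{t(1-\delta\chi(x))}(x)$, where $t$ decreases from $1$ to a small $t_0>0$. By Claim \ref{clseg} it has no zeros, its real part tends to $-\infty$ at $\pm i$ uniformly in $t$, and for $t=t_0$ its real part is negative on all of $I$. Thus $I$ contributes nothing. We conclude that $\widetilde F$ has exactly one zero in $D$.

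On the other hand, there is a real $x_0>0$ with $g(x_0)=2$. It lies in $D$ and satisfies $G(x_0)=x_0$. Therefore $\widetilde F(x_0)=F(x_0)=0$.

We now find a second zero. By Claim \ref{clgamma}, $F(x)=A(x-x_*)^j(1+o(1))$ with $A\neq0$ and $j\geq2$. As $\delta\to0$, the $j$ roots of $F=-\delta$ near $x_*$ approach $x_*$ along the $j$ equally spaced directions $\zeta$ for which $A\zeta^j<0$. If $j\geq3$, one of these directions points strictly into $D$. If $j=2$, the two directions are opposite. They are not tangent to $\gamma$, because $\re F\geq0$ on $\gamma$, so again one of them points strictly into $D$. Thus $\widetilde F$ has a zero in $D$ close to $x_*$. This contradiction proves the lemma.
\end{proof}

\subsection{Continuation in the distance between the poles}

\begin{proposition}\label{pall} One has $\mathcal A=(0,1)$.
\end{proposition}

The set $\mathcal A$ is closed in $(0,1)$, by Montel's theorem and Proposition \ref{pgerm}. So the proposition follows from the next two claims.

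\begin{claim} The set $\mathcal A$ contains all $a$ close enough to $1$.
\end{claim}

\begin{proof} Let $a\geq\frac12$ and $0<\delta<\frac14$. Let $\mathcal W$ be the set of admissible functions with $|W-1|\leq\delta$. It is convex and compact in the topology of locally uniform convergence. It contains the constant $R_*^k$ when $a$ is close to $1$, since $r_*<1-a$.

By Proposition \ref{padm}, all the corresponding sets $N$ lie in one compact set $X=\overline{\Pi_\varepsilon}$, $\varepsilon>0$. On $X$ the Cauchy estimates and the symmetry of $R$ give
$$R=R_*(1+O(\delta|\theta|^2)),\qquad\beta=\arg R=O(\delta|uv|),$$
with constants independent of $a$, $\delta$ and $W$. By \eqref{xi}, $\xi=R_*m\,(1+O(\delta|\theta|^2))$. Also $m\leq1-2c|\theta|^2$ on $X$ for some $c>0$. Fix $\delta$ so small that $\xi\leq R_*(1-c|\theta|^2)$ on $X\cap\{u>0\}$.

On $N\cap\{u>0\}$ we have $\xi>a=R_*-r_*$. Hence $|\theta|^2=O(r_*)$ on $N$. It follows that $Z_\pm=O(\sqrt{r_*})$ on $N$, and so $r=O(\sqrt{r_*})$ on $\Pi$. As $r(0)=r_*$ and $\re r>0$, we get $\mathcal T(\mathcal W)\subset\mathcal W$ for $a$ close to $1$.

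The map $\mathcal T$ is continuous on $\mathcal W$. Indeed, if $W_j\to W$, then $\mathcal TW_j\to\mathcal TW$ near $0$ by the Inverse Function Theorem, and hence on $\Pi$ by Vitali's theorem. The Schauder--Tychonoff theorem provides a fixed point. It yields a solution of \eqref{feq}, so it extends $R_a^k$ by Proposition \ref{pgerm}.
\end{proof}

\begin{claim} The set $\mathcal A$ is open.
\end{claim}

\begin{proof} Let $a_j\to a\in\mathcal A$. We mark the objects associated with $a_j$ by the index $j$, and we show that $a_j\in\mathcal A$ for large $j$.

Call $\varepsilon\in(0,1)$ {\it good} if $R_j$ extends to $\Pi_\varepsilon$ for large $j$ and converges there to $R$ locally uniformly. Let $\varepsilon_0$ be the infimum of the good numbers. By Proposition \ref{pgerm}, $\varepsilon_0<1$. Suppose that $\varepsilon_0>0$. The map $\varphi^{-1}:\Pi\to\Pi$ fixes $0$ and has relatively compact image. By the Schwarz Lemma there are $0<\varepsilon_1<\varepsilon_2<\varepsilon_0<\varepsilon_3$ such that the compact set $Y=\varphi^{-1}(\overline{\Pi_{\varepsilon_1}})$ lies in $N\cap\Pi_{\varepsilon_3}$. For large $j$ the functions $\varphi_j$, $\ell_j$ are defined near $Y$ and converge to $\varphi$, $\ell$. By Rouch\'e's theorem, $\varphi_j$ has an inverse $\Pi_{\varepsilon_2}\to Y$, which fixes $0$ and converges to $\varphi^{-1}$. By \eqref{feq}, the function $1-(\ell_j\circ\varphi_j^{-1})^k$ extends $R_j^k$ to $\Pi_{\varepsilon_2}$, and it converges uniformly to $W$. So $\varepsilon_2$ is good, a contradiction. Hence $\varepsilon_0=0$.

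Fix $\varepsilon>0$ so small that $R$ satisfies the inequality in (ii) wherever $u>0$ and $m\leq3\varepsilon$. The functions in (i) and (ii) are harmonic and vanish for $u=0$. Where they have constant sign for $u>0$, their derivatives in $u$ do not vanish on $u=0$, by Hopf's lemma. So the inequalities persist on compact sets under $C^1$-small perturbations that vanish for $u=0$. Thus, for large $j$, the function $R_j$ satisfies (i) on $\Pi_\varepsilon$ and (ii) on $\{\varepsilon<m\leq2\varepsilon\}$. Proposition \ref{ppole} extends $r_j$ to $\Pi$, with $\re r_j>0$ and $N_j\subset\overline{\Pi_{2\varepsilon}}$. Then $1-r_j^k$ is a symmetric extension of the germ $R_j^k$. It is admissible unless $\re\ell_j(\theta_j)^k>\frac12$ for some $\theta_j\in N_j$.

Suppose that the latter happens for infinitely many $j$. Passing to a subsequence, we get $\theta_j\to\theta_*\in\Pi$ and $\ell_j(\theta_j)\to z$, where $\re z\geq0$ and $\re z^k\geq\frac12$. By \eqref{k3},
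$$Z_+(\theta_*)Z_-(\theta_*)=z^2\notin(-\infty,0].$$
If $\theta_*\notin E$, then the numbers $Z_\pm(\theta_*)$ are real, one is non-positive, and hence both are negative. By \eqref{args}, $|\re\varphi_j(\theta_j)|\to\pi$, which is impossible. Therefore $\theta_*\in E$, $|\re\varphi(\theta_*)|\leq\frac\pi2$ and $\re\ell(\theta_*)^k\geq\frac12$. This contradicts Lemma \ref{lmain}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tan}] By Proposition \ref{pall}, $a\in\mathcal A$. The extensions exist by Propositions \ref{ppole} and \ref{padm} and Claim \ref{clcont}. Statement 1) follows from $\mathcal TW=W$ and Lemma \ref{lmain}. Under the assumptions of Statement 2) one has $\theta\in N$, $\varphi(\theta)=\psi$ and $\ell(\theta)=s$, so $s=r(\psi)$.

Finally, the map $\varphi^{-1}$ commutes with complex conjugation. Hence its boundary value $\theta_*=\varphi^{-1}(\frac\pi2)$ is a real point of $\Pi$. All real points of $\Pi$ lie in $E$. So $\varphi(\theta_*)=\frac\pi2$ and $r(\frac\pi2)=\ell(\theta_*)>0$. Lemma \ref{lmain} gives $r(\frac\pi2)^k<\frac12$. This proves Theorem \ref{tan}, and with it Theorem \ref{tmain}.
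\end{proof}

\end{document}
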